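# Unlikely Deadlines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which predictions about discounted repeated games survive incomplete information that is small ex ante, in the sense of Kajii and Morris (1997), when shocks may be correlated over time. With patient players, every uniformly strictly individually rational outcome is, up to probability $\varepsilon$, the unique rationalizable outcome of a game whose stage payoffs ever differ from the original ones with probability at most $\varepsilon$. The shocks are exogenous and bounded, the prior is common, and the discount factor stays fixed as $\varepsilon\to0$. Hence (i) no equilibrium is robust; and (ii) individual rationality is essentially the only robust prediction. The robust folk theorem of Chassang and Takahashi (2011) therefore depends on serial independence.

## 1 Introduction

Cartels, relational contracts and sovereign lending are all modeled as repeated games. Such games have many equilibria, so an analyst must choose one. She also knows that her description of payoffs is only approximately right: demand may collapse, or a partner may briefly have unusual motives. She would like her prediction to survive these possibilities, at least when they are very unlikely.

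The literature offers her two opposite answers. Weinstein and Yildiz (2013) show that any feasible and individually rational payoff can be made uniquely rationalizable by perturbing hierarchies of beliefs. Their perturbations are small in an *interim* sense, which places no bound on the prior probability that payoffs are misspecified. Chassang and Takahashi (2011) follow Kajii and Morris (1997) and require perturbations to be small *ex ante*. They find enough robust equilibria to prove a folk theorem. But they also require shocks to be *independent across periods*.

Which restriction makes the difference? In static games the ex ante requirement has real force: the risk-dominant equilibrium of a $2\times2$ coordination game survives every perturbation that is small ex ante. To our knowledge, it has been open whether repeated games have robust equilibria in this sense once independence is dropped. Theorem 1 settles the question under perfect monitoring, for any number of patient players and under the usual hypothesis of the folk theorem.

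1. **Selection: Any individually rational outcome.** Take any distribution over paths along which continuation payoffs stay uniformly above minmax. For every $\varepsilon>0$ there is a perturbed game whose unique rationalizable outcome is within $\varepsilon$ of it in total variation. With probability at least $1-\varepsilon$, every player has her original stage payoff, and knows it, in *every* period.

2. **Sharpness: Nothing else.** Limits of equilibrium outcomes of such games are individually rational. Up to its boundary, the set of individually rational outcomes is the smallest robust prediction.

3. **Non-robustness: No equilibrium survives.** No single outcome is robust. In the prisoner's dilemma, one arbitrarily unlikely perturbation forces the players to defect, and another forces them to cooperate.

Our perturbation is a public countdown to a *hearing*, at which the players are paid their continuation values. Each step of the countdown is very likely, so backward induction passes through it. The countdown is long, so it is almost never completed. The main obstacle is that shocks are exogenous and affect only current payoffs, while continuation values depend on all past play. The hearing must therefore extract the history from the players themselves, in every equilibrium and with bounded stakes.

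**Related Literature.** The closest papers are Chassang and Takahashi (2011) and Weinstein and Yildiz (2013). We obtain the unique selection of the latter from perturbations that are small in the sense of the former. The interim approach goes back to Rubinstein (1989) and Weinstein and Yildiz (2007), and was extended to dynamic games by Chen (2012) and Penta (2012). On the ex ante side, Hoshino and Ui (2026) give a recent non-robustness result for static games. Takahashi and Tercieux (2020) study sequential games under almost common certainty of payoffs, and Maor and Solan (2014) study grim trigger strategies with privately known discount factors.

Our induction along the countdown is a contagion argument of the kind in Frankel and Pauzner (2000) and Burdzy, Frankel and Pauzner (2001). It uses a technique from Koh, Sanguanmoo and Uzui (2024), who study a designer facing a binary-action coordination game. They chain likely moves toward a dominance region, bound the unlikely branch by its worst case, and keep that branch inside the region where uniqueness holds. Their signals react to play, whereas ours cannot.

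Three other ingredients have precedents. Weinstein and Yildiz (2013) make a player respond to past play through what it reveals about her payoffs. Abreu and Matsushima (1992) discipline reports by fines for disagreement. Our punishments adapt Fudenberg and Maskin (1986) and Abreu, Dutta and Smith (1994), and like Chassang and Takahashi (2011) we work with stage games augmented by continuation values.

Reputation effects also select among equilibria (Aumann and Sorin, 1989; Fudenberg and Levine, 1989). There the probability of the perturbation is fixed before players become patient. Here patience is fixed first. Bernheim and Dasgupta (1995) and Barlo and Ürgün (2011) study games in which the weight on the future eventually becomes small. In our games, with probability close to one, payoffs never change.

## 2 Model

**Environment.** There are $n\ge2$ players. Player $i$ has a finite action set $A_i$ with at least two elements, two of which we label $0$ and $1$. Her stage payoff is $g_i:A\to[0,1]$, where $A=\prod_iA_i$. The game is played at dates $t=0,1,\dots$, actions are observed, and the discount factor is $\delta\in(0,1)$. Let $V$ be the convex hull of $g(A)$, and define
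$$m_i=\min_{\alpha\in\Delta(A_{-i})}\max_{a_i}g_i(a_i,\alpha),\qquad V^*=\{v\in V: v_i>m_i\text{ for all }i\}.$$
The correlated minmax $m_i$ is at most the usual minmax, with equality when $n=2$. We maintain two assumptions:

(i) **Nontriviality.** $V^*$ is nonempty.

(ii) **Non-equivalent utilities.** For $i\ne j$, $g_j$ is not a positive affine transformation of $g_i$.

**Outcomes.** An *outcome* is a distribution $\nu$ over paths $(a_0,a_1,\dots)$. Outcomes form a compact metrizable space in the weak topology. Write $a_{<t}=(a_0,\dots,a_{t-1})$ and
$$G_{it}=(1-\delta)\sum_{k\ge0}\delta^kg_i(a_{t+k}).$$
For $\eta\ge0$, let $\mathrm{IR}_\eta$ be the closed set of outcomes with $\mathbb E_\nu[G_{it}\mid a_{<t}]\ge m_i+\eta$ almost surely, for all $i$ and $t$.

**Elaborations.** An *elaboration* is a process $(s_{1t},\dots,s_{nt},u_t)_{t\ge0}$ of private signals and stage payoff functions $u_{it}:A\to[-M,M]$. It takes finitely many values at each date. Its law is common knowledge and does not depend on play. At date $t$, player $i$ acts knowing only her *private history* $(s_{i,\le t},a_{<t})$. She maximizes $\mathbb E[(1-\delta)\sum_t\delta^tu_{it}(a_t)]$.

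Player $i$ is *normal* at $t$ if $\mathbb P(u_{it}=g_i\mid s_{i,\le t})=1$. We have an *$(\varepsilon,M)$-elaboration* if
$$\mathbb P(\text{every player is normal at every date})\ge1-\varepsilon .$$
Chassang and Takahashi (2011) bound the probability of a shock in each period, and assume independence. We bound the probability of a shock over the whole horizon, and allow dependence.

**Strategies and equilibria.** A pure strategy maps private histories to actions. Strategy spaces are compact metrizable and payoffs are continuous, so a mixed Nash equilibrium exists (Glicksberg, 1952).

A *best-response set* is a product $\Sigma=\prod_i\Sigma_i$ of nonempty closed sets of pure strategies such that each $\sigma_i\in\Sigma_i$ is an ex ante best response to some distribution on $\Sigma_{-i}$. A strategy is *rationalizable* if it belongs to a best-response set. The supports of a Nash equilibrium form such a set. We impose no refinement off the path.

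**Definition 1** (Selection). An outcome $\nu$ is *selectable* if there is $M$ with the following property. For every $\varepsilon>0$, there is an $(\varepsilon,M)$-elaboration in which all rationalizable profiles induce the same outcome, and this outcome is within $\varepsilon$ of $\nu$ in total variation.

**Definition 2** (Robustness). A closed set of outcomes is *robust* if, for every $M$ and every open set $O$ containing it, there is $\varepsilon>0$ such that every $(\varepsilon,M)$-elaboration has a Nash equilibrium with outcome in $O$. An outcome $\nu$ is robust if $\{\nu\}$ is.

## 3 Selection by unlikely deadlines

We first explain the construction informally, starting from the prisoner's dilemma.

**I. A deadline that rarely comes.** A public counter starts at $H$. In each period it falls by one with probability $1-p$, and otherwise returns to $H$. When it reaches zero, the market closes for a long time.

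If the counter reads one and $p$ is small, closure is nearly certain, so both players defect. If it reads two, tomorrow's play is nearly certain to be defection whatever happens today, so both defect again. This reasoning applies at every reading. Errors do not accumulate, because each step pins down behavior exactly and players discount the distant future. The required $p$ thus depends on $\delta$ but not on $H$. Yet a run of the counter ends in closure only with probability $(1-p)^H$.

**II. Selecting other outcomes.** Now fix a target equilibrium. Suppose that, at the deadline, each player is paid her continuation value in that equilibrium. If every stage game, augmented by continuation values, is solvable by dominance, the same induction selects the target. We obtain this property by auditing one randomly chosen player in each period. A player's expected penalty for disobeying is then the same whatever the others do.

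**III. Making exogenous shocks respond to play.** Such payments depend on the history, but a shock cannot. We therefore give each player rare private *impulses*, which make one random action dominant for one period.

Ask a player, the *judge*, to report a function of the other players' past impulses. Score her report only in the event that they have had an impulse in every period. This event is extremely unlikely, but no history rules it out, and on it impulses coincide with observed actions. If nothing else is at stake for her, the judge strictly prefers to report that function of the observed actions.

**IV. A player's own past.** A judge cannot be made to report her own past actions in this way, and she must have no stake in her report. The hearing handles both problems in three phases. Player 1 first announces the state of the target equilibrium while player 2 tries to match her, and each is paid according to the *other's* announcement. Player 2 then confesses her past actions while player 1 tries to match her, which copies those actions into player 1's record. Finally each judges the other. Payments come first, so their size need not grow with the length of the history.

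**Construction of the elaboration.** We describe the target by an automaton.

**Definition 3** (Plan). A *plan* consists of:

- a finite set of states $Q$, with initial state $q_0$;
- an exogenous process of finite-valued *sunspots* $(y_t)$, where player $i$ sees a component $y_{it}$ of $y_t$ at date $t$, and $y_t$ becomes public at $t+1$;
- recommendations $r_i(q,y_{it})\in A_i$ and a transition rule $q_{t+1}=\tau(q_t,a_t,y_t)$.

Its outcome is the law of play when everyone obeys. Let $w_{it}(q)\in[0,1]$ be the expectation of $G_{it}$ given $y_{<t}$, when play starts from $q$ at date $t$ and everyone obeys. Put
$$W_{it}(q,a)=(1-\delta)g_i(a)+\delta\,w_{i,t+1}\big(\tau(q,a,y_t)\big).$$
The plan is *solvable*, with margin $\kappa>0$, if for each $q$ the players can be ordered so that
$$\mathbb E\Big[\min_{a_{-i}}\big\{W_{it}(q,r_i,a_{-i})-W_{it}(q,b,a_{-i})\big\}\,\Big|\,y_{<t},y_{it}\Big]\ge\kappa \tag{1}$$
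for all $i$, $t$, all $(y_{<t},y_{it})$ of positive probability, and all $b\ne r_i:=r_i(q,y_{it})$. The minimum is over the $a_{-i}$ in which all players preceding $i$ obey.

Fix a solvable plan and $\varepsilon>0$. Set
$$M_0=3|Q|+\frac{\delta^{-|Q|}}{1-\delta},\qquad K=\frac{3M_0}{1-\delta},\qquad M=M_0+K,$$
and choose $\gamma,p\in(0,1)$ such that
$$\gamma\le\min\{1/4,\varepsilon/2\},\qquad 2\gamma+4M_0\Big(\gamma+\frac p{1-\delta}\Big)<\kappa. \tag{2}$$

**Definition 4** (Impulses and countdown). The following processes are independent of each other and of the sunspots.

(i) **Impulses.** The variables $x_{it}\in A_i\cup\{\varnothing\}$ are independent across $(i,t)$. With probability $\gamma2^{-t-1}/n$, player $i$ has an impulse and $x_{it}$ is uniform on $A_i$. Otherwise $x_{it}=\varnothing$.

(ii) **Countdown.** Choose integers $H_t\ge1$ with $\sum_t(1-p)^{H_t}\le\gamma$. Let $c_0=H_0$. If $c_t\ge1$, then $c_{t+1}=c_t-1$ with probability $1-p$. Otherwise there is a *reset* and $c_{t+1}=H_{t+1}$. Zero is absorbing, and $T\le\infty$ is the date at which it is reached.

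Player $i$'s signal is $s_{it}=(y_{it},y_{t-1},c_t,x_{it})$. Her stage payoff is
$$u_{it}(a)=\bar u_{it}(a)-K\,\mathbf 1\{x_{it}\ne\varnothing,\ a_i\ne x_{it}\}.$$
The *base payoff* $\bar u_{it}$ equals $g_i$ for $t<T$. For $t\ge T$ it consists only of the payments and fines below. At each $t\le T$, all players can compute $q_t$ from past actions and sunspots.

**Definition 5** (Hearing). The hearing starts at $T$ and concerns a finite list of questions, each with true answer $1$ (yes) or $0$ (no). Each question has a *witness* and a *clerk*, and receives one *testimony period* and one *verdict period*.

1. **Settlement.** For each $q\in Q$ there is a testimony period for the question "Is $q_T=q$?" Player 1 is the witness and player 2 is the clerk. If this is period $T+k$, player $i$'s prize is $\delta^{-k}w_{iT}(q)/(1-\delta)$. Player 1 receives her prize if $a_2=1$. Every other player receives hers if $a_1=1$.

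2. **Confession.** For each $t<T$ and $b\in A_2$ there is a testimony period for the question "Was $a_{2t}=b$?" Player 2 is the witness and player 1 is the clerk.

3. **Verdicts.** Each question then has its verdict period, in which its clerk acts as *judge*.

Each question has a *test* $\varphi\in\{0,1\}$:

- For the confession question $(t,b)$, $\varphi=1$ if and only if player 2 played $\mathbf 1\{a_{2t}=b\}$ in its testimony period.
- For the settlement question $q$, let $\hat a_{2t}$ be the first $b$, in a fixed order, such that player 1 played $1$ in the testimony period of $(t,b)$. Put $\hat a_{2t}=0$ if there is none. Let $\hat q$ be the state reached by running $\tau$ from $q_0$ on the profiles $(\hat a_{2t},a_{-2,t})$ and sunspots $y_t$, for $t<T$. Then $\varphi=1$ if and only if player 1 played $\mathbf 1\{\hat q=q\}$ in the testimony period of $q$.

No test depends on its judge's actions, or on any action taken in a verdict period. The fines are as follows.

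(a) In a testimony period, the clerk pays $3|Q|$ if her action differs from the witness's.

(b) In a verdict period, the witness pays $1$ unless the judge plays $1$.

(c) In a verdict period, let $E$ be the event that every player other than the judge has had an impulse at every earlier date. On $E$, the judge pays $1$ if her action differs from the value of $\varphi$ computed with those impulses in place of actions. Off $E$ she pays nothing.

(d) An *idle* player pays $1$ unless she plays $0$. The idle players are those other than the witness and clerk in a testimony period, those other than the judge in a verdict period, and everyone after the hearing.

Every payoff depends only on current actions and exogenous variables. Moreover $|\bar u_{it}|\le M_0$ and $|u_{it}|\le M$, and $M$ does not depend on $\varepsilon$. These elaborations yield our main result.

**Theorem 1.**

(i) **Selection.** *For every $\eta>0$ there is $\delta_\eta<1$ such that, for all $\delta>\delta_\eta$, every outcome in $\mathrm{IR}_\eta$ is selectable.*

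(ii) **Sharpness.** *For every $\delta$, the set $\mathrm{IR}_0$ is robust, and every robust set contains every selectable outcome. In particular, no outcome outside $\mathrm{IR}_0$ is selectable, and for $\delta>\delta_\eta$ every robust set contains $\mathrm{IR}_\eta$.*

(iii) **Non-robustness.** *There is $\bar\delta<1$ such that, for all $\delta>\bar\delta$, no outcome is robust.*

*Proof.* See Appendix A. ∎

## 4 Robustness and generalizations

**Patient vs impatient players.** Patience and our two assumptions are needed only to build solvable plans. Step 1 of Appendix A proves the following without them.

**Proposition 1.** *For every $\delta\in(0,1)$, the outcome of a solvable plan is selectable.*

In the prisoner's dilemma, permanent defection is a solvable plan with one state. So no outcome involving cooperation is robust, at any discount factor.

**Public and stationary shocks.** To destroy cooperation, neither private information nor a hearing is needed. What matters is how far ahead shocks can be foreseen.

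Call an elaboration *public* if all players see the same signal and it reveals $u_t$. Let $\mathcal F_t$ be generated by the signals up to $t$. For $L\ge1$, say that shocks are *$(\varepsilon,L)$-rare* if
$$\mathbb P(u_t\ne g)\le\varepsilon\quad\text{and}\quad\mathbb P(u_{t+L}\ne g\mid\mathcal F_t)\le\varepsilon\quad\text{for all }t.$$
Suppose each player has a strictly dominant stage action $d_i$. Suppose also that grim trigger strictly sustains a profile $a^*$:
$$\max_{a_i}g_i(a_i,a^*_{-i})-g_i(a^*)<\frac{\delta}{1-\delta}\big(g_i(a^*)-g_i(d)\big)\quad\text{for all }i. \tag{3}$$

**Proposition 2.** *There are constants $C_1,C_2>0$, depending only on $g$, $a^*$ and $\delta$, such that the following hold for all small $\varepsilon$.*

(i) *There is a public elaboration, driven by a stationary irreducible finite Markov chain, in which every subgame perfect equilibrium plays $d$ whenever $u_t=g$. Its shocks are $(\varepsilon,L)$-rare with $L\le C_1\log(1/\varepsilon)$, and $u_t\in\{g,0\}$.*

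(ii) *If $L\le C_2\log(1/\varepsilon)$, every public elaboration with $(\varepsilon,L)$-rare shocks has a subgame perfect equilibrium that plays $a^*$ with probability at least $1-\sqrt\varepsilon$ at each date.*

The proof is in Appendix B. For public shocks, then, a warning time of order $\log(1/\varepsilon)$ is necessary and sufficient to eliminate cooperation.

**Other notions of smallness.** Consider the event that no impulse or hearing ever occurs. On this event, every player assigns it probability at least $1-\varepsilon$ at date $0$. It is therefore common $(1-\varepsilon)$-belief in the sense of Monderer and Samet (1989). Requiring approximate common knowledge of payoffs at the start of play would not restore robustness.

**What we do not cover.** As in Chassang and Takahashi (2011), signals arrive over time. We do not know whether Theorem 1 holds if all information must arrive before play begins. The theorem also assumes perfect monitoring, and the bound $M$ depends on $\delta$. Finally, the judge's payoff depends on other players' signals, as Kajii and Morris (1997) allow for players who are not normal. We leave open the case in which players always know their own payoffs.

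## 5 Discussion

**Ex ante vs interim perturbations.** In a static game, a common prior limits how far contagion can spread from an unlikely event. Each type in a chain must assign substantial probability to the types before it, and the prior must make these beliefs consistent. Time relaxes this constraint. Everyone can be almost sure of tomorrow's step, at every step, although the whole sequence is very unlikely. Discounting makes confidence about the near future sufficient for incentives. This is why the two approaches disagree in static games and reach the same conclusion here.

**Implications for applications.** A prediction about a repeated game cannot be defended solely on the ground that omitted contingencies are rare. It also needs an assumption about how they are anticipated. Independence across periods is one such assumption, and Proposition 2 shows that short warning times are another when shocks are public. Neither can be checked from a sample of realized payoffs in which no shock has occurred.

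## Appendix A: Proofs

**Preliminaries.** Consider the elaboration of Section 3. Let $\sigma_i^*$ be the strategy that follows an impulse whenever there is one, and otherwise plays:

- $r_i(q_t,y_{it})$ at dates $t<T$;
- the true answer, as witness or clerk in a testimony period;
- the value of the test on the observed actions, as judge;
- $0$, when idle.

Fix a best-response set $\Sigma$. A strategy $\sigma_i$ *allows* a private history if $i$'s past actions in it are those chosen by $\sigma_i$. A private history of $i$ is *settled* if every $\sigma_i\in\Sigma_i$ that allows it agrees with $\sigma_i^*$ there. Play only produces histories allowed by the strategies in use, so strategies in $\Sigma$ behave like $\sigma^*$ at every settled history that is reached.

**Outline of proof.**

- Step 1 proves Proposition 1 by showing that every private history is settled. We treat impulses (1A), verdicts (1B), testimony (1C) and the countdown (1D), in that order.
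- Step 2 constructs a solvable plan for each outcome in $\mathrm{IR}_\eta$. With Step 1, this gives part (i) of Theorem 1.
- Step 3 proves parts (ii) and (iii).

### Step 1. The outcome of a solvable plan is selectable

**Step 1A. Impulses.**

**Lemma 1.** *Every private history with a current impulse is settled. Moreover, let $h$ be a date-$t$ private history allowed by $\sigma_i$. Against any distribution on $\Sigma_{-i}$, there is positive probability that $h$ is reached and all other players have had impulses at all dates before $t$.*

*Proof.* We use induction on $t$. Suppose the first claim holds before $t$, and let $h=(s_{i,\le t},a_{<t})$. Consider the event that $i$'s signals are $s_{i,\le t}$ and that $x_{jt'}=a_{jt'}$ for all $j\ne i$ and $t'<t$. It has positive probability, since the others' impulses are independent of $i$'s signals. On this event $h$ is reached, whichever $\sigma_{-i}\in\Sigma_{-i}$ is used. This proves the second claim at $t$.

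Suppose $\sigma_i\in\Sigma_i$ ignores an impulse at $h$. Its continuation payoff is at most $M_0-(1-\delta)K=-2M_0$. Following every impulse from $h$ onward yields at least $-M_0$. Since $h$ has positive probability, $\sigma_i$ is not a best response, a contradiction. ∎

The remaining steps share one comparison. Suppose $\sigma_i\in\Sigma_i$ plays $b\ne\sigma^*_i(h)$ at an allowed date-$t$ history $h$ with no current impulse. Let $\sigma_i'$ switch to $\sigma_i^*$ at $h$ and all its successors. We run $\sigma_i$ and $\sigma_i'$ on the same exogenous variables and against the same $\sigma_{-i}$, drawn from the distribution that justifies $\sigma_i$. The others' date-$t$ actions are then the same in the two plays. By Lemma 1, we have a contradiction if $\sigma_i'$ does strictly better conditional on $h$.

Whether $h$ is reached depends only on $\sigma_{-i}$, $y_{<t}$, $y_{it}$, $c_{\le t}$, $x_{<t}$ and $x_{it}$. Conditional on $h$, therefore, the others' current impulses and all later impulses keep their prior law. The probability that any of them occurs is at most $\gamma$. Likewise, $y_t$ has its law given $(y_{<t},y_{it})$.

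**Step 1B. Verdicts.**

**Lemma 2.** *All private histories in verdict periods and after the hearing are settled.*

*Proof.* After the hearing, a player's payoff depends only on her own action and impulse. The action prescribed by $\sigma_i^*$ is the unique maximizer in every period.

Now fix $T$ and work backward through the finitely many verdict periods. Suppose all histories after the verdict period $t$ are settled. Under $\sigma^*$, no later action depends on the actions at $t$. The two plays therefore give the same payoffs after $t$, and only the current payoff matters.

A player other than the judge affects her current payoff only through fine (d), so she strictly prefers $0$. The judge's payoff is zero off $E$. On $E$, the others' impulses equal their observed actions by Lemma 1. She then pays fine (c) exactly when she departs from $\sigma_i^*(h)$. Lemma 1 also gives $\mathbb P(E\mid h)>0$, so $\sigma_i'$ does strictly better. ∎

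**Step 1C. Testimony.**

**Lemma 3.** *All private histories in testimony periods are settled.*

*Proof.* Fix $T$ and work backward. Suppose all histories after the testimony period $t$ are settled. Later testimony under $\sigma^*$ depends only on play before $T$ and on exogenous variables. After $t$, the two plays can therefore differ only in the judges' actions.

A judge who follows $\sigma^*$ pays fine (c) only if she has an impulse herself, and whether she then pays is exogenous. So only two things matter for player $i$: her current payoff, and the fines (b) that she pays as a witness. We take the three roles in turn.

*Idle players.* An idle player is never a witness. Her current action affects her payoff only through fine (d), so she strictly prefers $0$.

*The witness.* Her current payoff does not depend on her own action. That action enters only the test of the current question. With probability at least $1-\gamma$, no impulse occurs after $t$. On this event the judge reports the test correctly, and the test equals $1$ exactly when the witness gave the true answer. For a confession question this is the definition of the test. For a settlement question, player 1 goes on to play the true answers throughout the confession phase, so that $\hat q=q_T$. Thus the true answer lowers the probability of the fine by at least $1-2\gamma>0$.

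*The clerk.* By the previous case, the witness gives the true answer unless she has an impulse. Giving the true answer therefore lowers the clerk's expected fine (a) by at least $3|Q|(1-2\gamma)\ge\frac32|Q|$. Her action enters at most $|Q|$ tests. Each is judged at a later date and carries a fine of $1$. So she strictly prefers the true answer. ∎

**Step 1D. The countdown.**

**Lemma 4.** *All private histories are settled.*

*Proof.* We use induction on the current reading $c$ of the counter, for all dates at once. Lemmas 1–3 cover $c=0$. Let $c\ge1$, and suppose all histories with a smaller reading are settled. Fix a date $t$ with $c_t=c$ and a state $q_t=q$. Within this case we use a second induction, along the order of players attached to $q$. Thus all players preceding $i$ obey unless they have an impulse.

Let $\mathcal G$ be generated by $\sigma_{-i}$ and all exogenous variables up to date $t$. Take either of the two plays. Let $a$ be its profile at $t$, and let $q'=\tau(q,a,y_t)$. We claim that, on the event that $h$ is reached,
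$$\Big|\,\mathbb E\Big[(1-\delta)\sum_{k\ge1}\delta^{k-1}u_{i,t+k}(a_{t+k})\,\Big|\,\mathcal G\Big]-w_{i,t+1}(q')\Big|\le\xi:=2M_0\Big(\gamma+\frac p{1-\delta}\Big). \tag{4}$$

To see this, consider the *ideal* continuation. It has the same sunspots, no impulses or resets after $t$, and everyone follows $\sigma^*$. The plan is then obeyed from $t+1$ until the hearing starts at $T=t+c$. No fines are paid, and player $i$ receives exactly the prize for the true state $q_T$. Her normalized payoff from $T$ onward is $w_{iT}(q_T)$. By the definition of $w$, the ideal continuation has conditional expected value $w_{i,t+1}(q')$.

Suppose there is no impulse or reset at dates $t+1,\dots,t+k$. Then the counter is below $c$ at those dates, so actual play and payoffs coincide with the ideal ones through $t+k$. The complementary event has conditional probability at most $\gamma+pk$. Impulses are always followed, so all realized payoffs lie in $[-M_0,M_0]$. The left side of (4) is therefore at most
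$$2M_0(1-\delta)\sum_{k\ge1}\delta^{k-1}(\gamma+pk)=\xi .$$
This bound uses nothing about behavior after a reset beyond Lemma 1.

By (4), the gain from $\sigma_i'$ conditional on $h$ is at least
$$\mathbb E\big[W_{it}(q,r_i,a_{-i})-W_{it}(q,b,a_{-i})\mid h\big]-2\xi .$$
Unless another player has a current impulse, $a_{-i}$ is admissible in the minimum in (1). All differences of $W_{it}$ lie in $[-1,1]$. The gain is thus at least $\kappa-2\gamma-2\xi$, which is positive by (2). ∎

*Proof of Proposition 1.* Since $\Sigma$ was arbitrary, Lemma 4 shows that every rationalizable profile generates the same play as $\sigma^*$. Some impulse occurs with probability at most $\gamma$. If $T<\infty$, then for some $t$ the counter was set to $H_t$ at date $t$ and then fell $H_t$ times without a reset. Hence $\mathbb P(T<\infty)\le\sum_t(1-p)^{H_t}\le\gamma$.

With probability at least $1-2\gamma\ge1-\varepsilon$, there is thus no impulse and no hearing. On this event every player is always normal, and play coincides with that of the plan. So we have an $(\varepsilon,M)$-elaboration whose unique rationalizable outcome is within $\varepsilon$ of the plan's. ∎

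### Step 2. Solvable plans for individually rational outcomes

Fix $\eta>0$ and let $C=\{v\in V:v_i\ge m_i+\eta\text{ for all }i\}$. If $C$ is empty then so is $\mathrm{IR}_\eta$, so assume it is not. Let $\mu^i\in\Delta(A)$ combine a distribution on $A_{-i}$ that attains $m_i$ with a fixed pure best reply of player $i$. Then $g_i(\mu^i)=m_i$.

**Step 2A. Punishments.** The next lemma adapts an argument of Abreu, Dutta and Smith (1994).

**Lemma 5.** *There are $z^1,\dots,z^n\in V^*$ with $z^i_i<\min_{v\in C}v_i$ and $z^i_i<z^j_i$ for all $j\ne i$.*

*Proof.* Let $\ell_i=\inf_{v\in V^*}v_i$. Moving any $v\in V^*$ slightly toward $g(\mu^i)$ keeps it in $V^*$ and lowers $v_i$. So $g_i$ is not constant, and by compactness $\min_{v\in C}v_i>\ell_i$.

The set $V^*$ is nonempty and relatively open in $V$. It therefore contains a closed ball of the affine hull of $V$, with center $z$ and radius $\rho>0$. Project the $i$th coordinate vector orthogonally onto the linear space parallel to that hull. The projection is nonzero because $g_i$ is not constant. Normalize it to a unit vector $e^i$. By non-equivalent utilities, the $e^i$ are distinct. Hence the points $o^i=z-\rho e^i\in V^*$ satisfy $o^i_i<o^j_i$ for $j\ne i$.

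Choose $v^i$ in the closure of $V^*$ with $v^i_i=\ell_i$. For $\lambda\in(0,1]$, put $z^i=(1-\lambda)v^i+\lambda o^i\in V^*$. Since $v^i_i\le v^j_i$, we have $z^i_i<z^j_i$. For small $\lambda$ we also have $z^i_i<\min_{v\in C}v_i$. ∎

Choose $\beta^i\in\Delta(A)$ with $g(\beta^i)=z^i$. Choose $\theta\in(0,1)$ so small that the vectors $f^i=\theta g(\mu^i)+(1-\theta)z^i$ satisfy $f^j_i>z^i_i$ for all $j\ne i$. Put
$$D=\min_i(z^i_i-f^i_i)=\theta\min_i(z^i_i-m_i)>0,\qquad\delta_\eta=\max\Big\{1-\theta,\frac n{n+D}\Big\}.$$

**Step 2B. The plan.**

**Lemma 6.** *If $\delta>\delta_\eta$, every $\nu\in\mathrm{IR}_\eta$ is the outcome of a solvable plan.*

*Proof.* Let $Q=\{N,P_1,\dots,P_n,R_1,\dots,R_n\}$ and $q_0=N$. Put $\pi=(1-\delta)(1-\theta)/(\delta\theta)$, which lies in $(0,1)$. The sunspot $y_t$ lists:

- a profile $\zeta_t(N)$, where the sequence $(\zeta_t(N))_t$ has law $\nu$;
- profiles $\zeta_t(P_i)\sim\mu^i$ and $\zeta_t(R_i)\sim\beta^i$, for each $i$;
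- an audited player $j_t$, drawn uniformly;
- a coin that shows heads with probability $\pi$.

Apart from the dependence within $(\zeta_t(N))_t$, all these variables are independent. Player $i$ sees $y_{it}=(\zeta_{it}(q))_{q\in Q}$, and her recommendation in state $q$ is $\zeta_{it}(q)$.

The *default successor* $q^+$ of $q$ is $R_i$ if $q=P_i$ and the coin shows heads, and is $q$ otherwise. If the audited player disobeys, the next state is $P_{j_t}$. Otherwise it is $q^+$. Under obedience the state remains $N$, so the outcome is $\nu$.

We have $w_t(N)\in C$ because $\nu\in\mathrm{IR}_\eta$, and $w_t(R_i)=z^i$. Also $w_t(P_i)=f^i$, since by the choice of $\pi$
$$f^i=(1-\delta)g(\mu^i)+\delta\big(\pi z^i+(1-\pi)f^i\big).$$
By Lemma 5 and the choice of $\theta$,
$$w_{it}(q)\ge z^i_i\ge f^i_i+D\quad\text{for every }q\ne P_i. \tag{5}$$
For any $a_{-i}$ and any $b\ne r_i$, the difference in (1) equals
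$$(1-\delta)\big[g_i(r_i,a_{-i})-g_i(b,a_{-i})\big]+\delta\,\mathbf 1\{j_t=i\}\big[w_{i,t+1}(q^+)-f^i_i\big]. \tag{6}$$
Place player $i$ last in state $P_i$, and order the players arbitrarily otherwise.

*Case 1: $q\ne P_i$.* Then $q^+\ne P_i$. By (5) and (6), the left side of (1) is at least $\delta D/n-(1-\delta)>0$.

*Case 2: $q=P_i$.* All other players obey. Conditional on $(y_{<t},y_{it})$, their profile has the minmaxing distribution, to which $r_i$ is a best reply. So the first term of (6) has nonnegative expectation. The second has expectation $\delta\pi(z^i_i-f^i_i)/n\ge\delta\pi D/n>0$.

The smaller of these two bounds is a margin for the plan. ∎

Lemma 6 and Proposition 1 prove part (i) of Theorem 1.

### Step 3. Robust predictions

**Lemma 7.** *Let $\nu$ be a Nash equilibrium outcome of an $(\varepsilon,M)$-elaboration. For every $i$, $t$ and $h\in A^t$,*
$$\mathbb E_\nu\big[\mathbf 1\{a_{<t}=h\}(G_{it}-m_i)\big]\ge-2(M+1)\varepsilon .$$

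*Proof.* Let player $i$ follow her equilibrium strategy unless $a_{<t}=h$. In that case, at each date from $t$ onward, let her maximize the conditional expectation of the current $g_i$. Whatever her belief about $a_{-i}$, this expectation is at least $m_i$. The deviation changes nothing before $t$ or off $h$, and under it $\mathbb E[\mathbf 1\{a_{<t}=h\}(G_{it}-m_i)]\ge0$.

Outside an exogenous event of probability at most $\varepsilon$, her stage payoff is $g_i$ at every date. Replacing her true payoffs by $g_i$ therefore changes the expectation of her date-$t$ continuation payoff on $\{a_{<t}=h\}$ by at most $(M+1)\varepsilon$, under either strategy. The deviation is unprofitable, and the inequality follows. ∎

*Proof of part (ii).* Suppose $\mathrm{IR}_0$ is not robust. Then there are $M$, an open set $O\supseteq\mathrm{IR}_0$, and equilibrium outcomes $\nu_k\notin O$ of $(\varepsilon_k,M)$-elaborations with $\varepsilon_k\to0$. A subsequence converges to some $\nu\notin O$. The integrand in Lemma 7 is continuous, so $\nu\in\mathrm{IR}_0$. This is a contradiction.

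Next let $\nu$ be selectable, and take a closed set that does not contain it. Choose disjoint open sets $O$ and $O'$ containing that set and $\nu$ respectively. For all small $\varepsilon$, the elaboration in Definition 1 has a single equilibrium outcome, and it lies in $O'$. So the closed set is not robust. ∎

*Proof of part (iii).* By the proof of Lemma 5, $V^*$ contains two distinct points $g(\alpha)$ and $g(\alpha')$. Independent repetition of $\alpha$ and of $\alpha'$ gives two distinct outcomes. For some $\eta>0$, both lie in $\mathrm{IR}_\eta$ at every discount factor. If $\delta>\bar\delta:=\delta_\eta$, parts (i) and (ii) show that every robust set contains both. ∎

## Appendix B: Public shocks

*Proof of Proposition 2(i).* Let $\beta>0$ be the smallest stage loss from not playing a dominant action. Choose $p\in(0,1)$ and an integer $S\ge1$ such that
$$\frac p{1-\delta}+\delta^S<(1-\delta)\beta .$$
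The chain has *open* states $1,\dots,H$, with payoffs $g$, and *closed* states $0,-1,\dots,1-S$, with payoffs zero. An open state $c$ moves to $c-1$ with probability $1-p$, and otherwise resets to $H$. A closed state $c$ moves to $c-1$, except that $1-S$ moves to $H$. Start the chain from its stationary distribution.

Fix a subgame perfect equilibrium and an open state $c$. Suppose that $d$ is played at every history with an open state below $c$. Let the state at date $t$ be $c$. If $k\le S$ and there is no reset by $t+k$, the stage payoff at $t+k$ does not depend on play at $t$. A player's current action therefore changes her normalized continuation payoff by at most
$$(1-\delta)\sum_{k\ge1}\delta^{k-1}\big(pk+\mathbf 1\{k>S\}\big)=\frac p{1-\delta}+\delta^S<(1-\delta)\beta .$$
So $d$ is played in state $c$. By induction it is played in every open state.

Let $L=H+S$. If the state at $t+L$ is closed, then it equaled $0$ at one of the last $S$ dates up to $t+L$. That visit was preceded by $H$ consecutive downward moves from state $H$, all after $t$. Hence $\mathbb P(u_{t+L}\ne g\mid\mathcal F_t)\le S(1-p)^H$. By stationarity, $\mathbb P(u_t\ne g)$ obeys the same bound. Take $H=\lceil p^{-1}\log(S/\varepsilon)\rceil$. Since $p$ and $S$ do not depend on $\varepsilon$, we have $L=O(\log(1/\varepsilon))$. ∎

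*Proof of Proposition 2(ii).* Condition (3) implies $g_i(a^*)>g_i(d)$. Choose $\Lambda>2$ so large that (3) still holds with $\delta(1-2/\Lambda)$ in place of $\delta$. Put $C_2=1/(2\log\Lambda)$, so that $\Lambda^L\varepsilon\le\sqrt\varepsilon\le1$. Define
$$\Phi_t=\sum_{k=0}^{L-1}\Lambda^k\,\mathbb P(u_{t+k}\ne g\mid\mathcal F_t),$$
and call date $t$ *calm* if $\Phi_t<1$. The term $k=0$ is an indicator, so $u_t=g$ at calm dates. At a calm date,
$$\mathbb E[\Phi_{t+1}\mid\mathcal F_t]\le\Phi_t/\Lambda+\Lambda^{L-1}\varepsilon\le2/\Lambda .$$
By Markov's inequality, the next date is calm with conditional probability at least $1-2/\Lambda$.

Consider the following profile. At a date that is not calm, play a fixed Nash equilibrium of $u_t$. At a calm date, play $a^*$ if $a^*$ was played at all earlier calm dates, and play $d$ otherwise.

Unless the date is calm and $a^*$ is prescribed, play is a stage equilibrium and does not affect the future. In the remaining case, a deviation costs $g_i(a^*)-g_i(d)$ at every later calm date. Its expected discounted cost is at least
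$$\sum_{k\ge1}\delta^k(1-2/\Lambda)^k\big(g_i(a^*)-g_i(d)\big),$$
which exceeds the current gain by the choice of $\Lambda$. By the one-shot deviation principle, the profile is subgame perfect. On its path $a^*$ is played at every calm date, and
$$\mathbb P(t\text{ is not calm})\le\mathbb E\,\Phi_t\le\Lambda^L\varepsilon\le\sqrt\varepsilon .$$
∎
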